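\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\newtheorem{proposition}{\textbf{Proposition}}[section]
\newtheorem{lemma}[proposition]{\textbf{Lemma}}
\newtheorem{theorem}[proposition]{\textbf{Theorem}}
\newtheorem{question}[proposition]{\textbf{Question}}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{\textbf{Definition}}
\newtheorem{remark}[proposition]{\textbf{Remark}}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\SU}{{\rm SU}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cK}{{\mathcal K}}

\begin{document}

\title[Minimal surfaces of fixed genus in the 3-sphere]{Real holomorphic sections and minimal surfaces of fixed genus in the 3-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}


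\begin{abstract}
We prove that the round 3-sphere contains infinitely many closed immersed minimal surfaces of each genus $g\geq2$. Their conformal types are Zariski dense in the moduli space of curves, and the number of those with area at most $a$ grows at least like $a^{6g-6}$. The surfaces are assembled from a three-ended piece, obtained by twisting a family of flat connections along the kernel of a nilpotent Higgs field.
\end{abstract}
\maketitle

\tableofcontents

\section*{Introduction}

In 1970, Lawson proved that the round 3-sphere contains closed minimal surfaces of every genus \cite{La}. The supply of such surfaces in a given genus is well understood only in genus zero and one. A minimal 2-sphere is totally geodesic \cite{Al}. The Clifford torus is the only embedded minimal torus \cite{Bre}, while there are infinitely many immersed ones \cite{La}, \cite{Ot}, \cite{Hi}, \cite{Car}. In higher genus there are constructions by reflection \cite{La}, \cite{KPS}, by doubling \cite{KY}, by loop groups \cite{HHT} and by eigenvalue optimization \cite{KKMS}, among others. They produce infinite sequences of examples by letting the genus grow. To our knowledge, only finitely many closed minimal surfaces of any given genus $g\geq2$ were known, even if self-intersections are allowed. (Branch points are not allowed in this paper.) For embedded surfaces the genus bounds the area \cite{CW}, and the space of surfaces of a given genus is compact \cite{CS}.

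A related question asks which compact Riemann surfaces admit a conformal minimal immersion into $S^3$. In $S^4$ they all do, by a theorem of Bryant \cite{Bry}; see \cite{Can} for large families of branched examples in spheres of even dimension. For $S^3$, an algebraic restriction on the Riemann surface had been neither found nor ruled out.

A minimal surface in $S^3$ is encoded by a family of flat connections depending on $\lambda\in\C^*$ and unitary along the unit circle \cite{Hi}. In the language of Biswas, Heller and R\"oser \cite{BHR}, this is a real holomorphic section of the Deligne--Hitchin moduli space. They found a simple way of making such families \cite[Proposition~2.11, Theorem~3.4]{BHR}: start with the constant family given by an irreducible unitary connection, add a small nilpotent Higgs field, and twist the result by a $\lambda$-dependent gauge transformation along the kernel of that field. They used it to answer a question of Simpson. The maps produced in this way are only equivariant, as there is no reason for their monodromy to vanish.

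The aim of this paper is to obtain closed surfaces. The outcome is Theorem \ref{main}: \emph{for every $g\geq2$ and every proper closed subvariety $Z$ of the moduli space $\mathcal M_g$ there is a constant $c>0$ such that, for all large $a$, the 3-sphere contains at least $c\,a^{6g-6}$ pairwise non-congruent closed minimal surfaces of genus $g$ with area at most $a$ and conformal type outside $Z$.}

We now describe the contents of the sections, together with the earlier work on which they draw. Section \ref{se1} recalls the associated family, the method of Dorfmeister, Pedit and Wu \cite{DPW}, and Otsuki's rotational cylinders. In Section \ref{se2} we deform and twist a connection with finite dihedral monodromy. This gives a minimal sphere with three ends, each asymptotic to a rotational cylinder. The surface is one of the trinoids of Schmitt, Kilian, Kobayashi and Rossman \cite{SKKR}, and our treatment of its ends follows Kilian, Rossman and Schmitt \cite{KRS}. We include proofs, because they are short in the symmetric case and we need an estimate which they contain.

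The main new step is in Section \ref{se3}, where we prove that the trinoid is infinitesimally determined by the fluxes of its ends (Theorem \ref{rigid}). We show that the recursion of Pinkall and Sterling \cite{PS} acts on the relevant space of Jacobi fields, and that an eigenvector would be a symmetry which the twisted family does not have. For trinoids in $\R^3$, nondegeneracy was proved in \cite{KKR} by a different argument.

In Section \ref{se4} we join $2g-2$ trinoids along $3g-3$ long cylinders. The analytic scheme is the end-to-end gluing developed for constant mean curvature surfaces in $\R^3$ \cite{KMP}, \cite{Ra}, \cite{JP}. The device of closing a very long neck by a small change of its weight goes back to Kapouleas \cite{Ka}, and Haskins and Kapouleas used it to find infinitely many special Legendrian surfaces of each odd genus in $S^5$ \cite{HK}. In our case the remaining conditions are solved by the rigidity of a chain of regular tetrahedra. Finally, in Section \ref{se5} we locate the conformal types and count the surfaces.

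\section{Minimal surfaces and families of flat connections}\label{se1}

\subsection{The associated family}

Let $f$ be a conformal minimal immersion of a Riemann surface into $S^3=\SU(2)\subset\R^4$, with unit normal $N$. In a local coordinate $z$, write its fundamental forms as $e^{2u}|dz|^2$ and ${\rm Re}(Q\,dz^2)$. The equations of Gauss and Codazzi are
\begin{equation}\label{GC}
4u_{z\bar z}=-e^{2u}+|Q|^2e^{-2u},\qquad Q_{\bar z}=0 .
\end{equation}
They hold if and only if $d+\alpha^\lambda$ is flat for all $\lambda\in\C^*$, where
\begin{equation}\label{alpha}
\alpha^\lambda=\frac12\begin{pmatrix}u_z&\lambda^{-1}e^u\\ Qe^{-u}&-u_z\end{pmatrix}dz
+\frac12\begin{pmatrix}-u_{\bar z}&-\overline Qe^{-u}\\ -\lambda e^u&u_{\bar z}\end{pmatrix}d\bar z .
\end{equation}
The family is real, in the sense that $(\alpha^\lambda)^*=-\alpha^{1/\bar\lambda}$. Conversely, let $(u,Q)$ solve \eqref{GC}, and let $F^\lambda$, $|\lambda|=1$, be $\SU(2)$-valued solutions of $dF^\lambda=F^\lambda\alpha^\lambda$. Differentiation shows that
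\begin{equation}\label{sym}
f=F^{i}(F^{-i})^{-1},\qquad N=F^{i}\,{\rm diag}(i,-i)\,(F^{-i})^{-1}
\end{equation}
are a minimal immersion with data $(u,Q)$ and its normal.

The linearization of the mean curvature is the operator $\cL=\Delta+2+|{\rm II}|^2$. The functions in its kernel are the \emph{Jacobi fields}; they are the solutions of
\begin{equation}\label{jac}
\psi_{z\bar z}=-\tfrac12\big(e^{2u}+|Q|^2e^{-2u}\big)\psi .
\end{equation}

\subsection{The Iwasawa factorization}

We work with loops $S^1\to\SL(2,\C)$ of Sobolev class $H^1$. Every loop is uniquely a product $FB$, where $F$ is unitary and $B$ extends holomorphically to the unit disc, with $B(0)$ upper triangular with positive diagonal. The factors depend smoothly on the loop; see \cite[Chapter~8]{PrSe} and \cite{DPW}.

\begin{lemma}[\cite{DPW}]\label{dpw}
Let $\Psi=FB$ be a holomorphic map into the loop group with
\[
\Psi^{-1}d\Psi=\eta=\begin{pmatrix}0&\lambda^{-1}\\ c(z,\lambda)&0\end{pmatrix}dz ,
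\]
where $c$ is polynomial in $\lambda$. Then $F^{-1}dF$ has the form \eqref{alpha}, with $e^u=2B_{11}(0)^2$ and $Q=4c(z,0)$.
\end{lemma}

\begin{proof}
The form $\alpha=F^{-1}dF$ is skew-Hermitian on the circle, and
\begin{equation}\label{gauge}
\alpha=B\eta B^{-1}-dB\,B^{-1}.
\end{equation}
The right-hand side has the same polar part at $\lambda=0$ as \eqref{alpha}. Its $(0,1)$-part at $\lambda=0$ is upper triangular with the diagonal shown in \eqref{alpha}. Hence $\alpha$ has the form \eqref{alpha} for some $Q$. The coefficient of $\lambda^{-1}$ in ${\rm tr}\big(\alpha(\partial_z)^2\big)$ is $Q/2$ by \eqref{alpha}, and it is $2c(z,0)$ by \eqref{gauge}.
\end{proof}

\subsection{The flux}

Let $\epsilon_1,\dots,\epsilon_4$ be the standard basis of $\R^4=\C^2$. We identify
\[
\Lambda^2\R^4=\mathfrak{so}(4)=\R^3\oplus\R^3,\qquad K=(K^+,K^-),
\]
so that both components of $\epsilon_3\wedge\epsilon_4$ are unit vectors. The group $\SO(4)$ acts through its quotient $\SO(3)\times\SO(3)$. The normal component of the Killing field $K$ along $f$ is denoted by $\psi_K$; it is the pairing of $K$ with $f\wedge N$.

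If $f$ is any immersion and $H={\rm tr}\,{\rm II}$, then $\Delta f=-2f+HN$. So for a compact domain $U$ with outer conormal $\nu$,
\begin{equation}\label{flux}
\int_{\partial U}f\wedge\nu=\int_UH\,f\wedge N .
\end{equation}
On a minimal surface, the \emph{flux} $\frac1{2\pi}\int_\gamma f\wedge\nu$ of a cooriented closed curve $\gamma$ therefore depends only on its homology class.

\subsection{The rotational cylinders}\label{cyl}

For $0<w<1/2$, let $r(x)$ be the smooth positive periodic solution of
\[
(r')^2=r^2(1-r^2)-w^2
\]
which has a strict minimum at $x=0$, and let $T(w)$ be its period. Put $\vartheta(x)=\int_0^xw/(1-r^2)$ and $\Theta(w)=\vartheta(T(w))$. Then
\[
f_w(x,y)=\big(re^{iy},\ \sqrt{1-r^2}\,e^{i\vartheta}\big),\qquad (x,y)\in\R\times\R/2\pi\mathbb Z ,
\]
is a conformal minimal immersion. We always give it the normal along which the distance from the axis $\{0\}\times S^1$ increases. In the coordinate $x+iy$ its data are $Q=w$ and $u=u_w:=\log r$, and
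\begin{equation}\label{first}
(u_w')^2+e^{2u_w}+w^2e^{-2u_w}=1 .
\end{equation}
Its flux in the direction of increasing $x$ is $w\,\epsilon_3\wedge\epsilon_4$. If $R_\theta$ denotes the rotation of the second factor of $\C^2$ by $\theta$, then
\begin{equation}\label{per}
f_w(x+T(w),y)=R_{\Theta(w)}f_w(x,y).
\end{equation}
The function $\Theta$ is real analytic. It tends to $\pi$ as $w\to0$ and to $\sqrt2\pi$ as $w\to1/2$ \cite{Ot}, so the zeros of $\Theta'$ are isolated.

By \eqref{first}, the Jacobi equation of $f_w$ is
\begin{equation}\label{jaccyl}
\psi_{xx}+\psi_{yy}+2\big(1-(u_w')^2\big)\psi=0 .
\end{equation}
Let $\cW$ be the six-dimensional space of real solutions which involve only the Fourier modes $e^{imy}$ with $|m|\leq1$. The Wronskian $\int(\psi_x\widetilde\psi-\psi\widetilde\psi_x)\,dy$ does not depend on $x$, and it is a symplectic form on $\cW$.

\begin{lemma}\label{modes}
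The elements of $\cW$ and their derivatives grow at most linearly, and no nonzero element decays exponentially. Every $\psi_K$ lies in $\cW$, and its mode $m=0$ is a multiple of $u_w'$. The function $\psi_K$ is itself a multiple of $u_w'$ if and only if $K$ commutes with $\epsilon_3\wedge\epsilon_4$.
\end{lemma}

\begin{proof}
The centralizer of $\epsilon_3\wedge\epsilon_4$ is spanned by $\epsilon_1\wedge\epsilon_2$ and $\epsilon_3\wedge\epsilon_4$, whose normal components are $0$ and $\pm u_w'$. For $K$ in its four-dimensional orthogonal complement, $\psi_K$ involves only the modes $\pm1$. A Killing field tangent to $f_w$ preserves the curvature $1-w^2/r^4$, so it is a multiple of $\epsilon_1\wedge\epsilon_2$. Hence the bounded functions $\psi_K$ account for all solutions with modes $\pm1$. The equation for the mode $0$ has the periodic solution $u_w'$, so all its solutions grow at most linearly. An exponentially decaying element of $\cW$ thus has zero Wronskian with all of $\cW$, and it vanishes.
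\end{proof}

\section{A real section on the thrice punctured sphere}\label{se2}

\subsection{Twisting along a nilpotent Higgs field}\label{twist}

Fix $0<w<4/9$, and put
\[
M=\C P^1\setminus\{z^3=1\},\qquad Q\,dz^2=\frac{9wz}{(z^3-1)^2}\,dz^2 .
\]
The differential is invariant under the dihedral group $D_3$ generated by $z\mapsto e^{2\pi i/3}z$ and $z\mapsto1/z$. Consider the equation
\begin{equation}\label{ode}
\phi''=S\phi,\qquad S=\tfrac14(\lambda+\lambda^{-1})Q ,
\end{equation}
for densities $\phi\,(dz)^{-1/2}$; it keeps its form under M\"obius changes of the coordinate. For the row vector $(\phi',\phi)$ it is the system with coefficient matrix
\[
\begin{pmatrix}0&1\\0&0\end{pmatrix}dz+(\lambda^{-1}+\lambda)\begin{pmatrix}0&0\\Q/4&0\end{pmatrix}dz .
\]
The first term is the projective structure of the round sphere. Its monodromy on the orbifold $M/D_3$ is unitary and irreducible. The second term is a nilpotent Higgs field. We twist along its kernel by ${\rm diag}(\sqrt\lambda,1/\sqrt\lambda)$ (a similar gauge transformation appears in \cite{BHR}), and get
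\begin{equation}\label{pot}
\eta=\begin{pmatrix}0&\lambda^{-1}\\ \frac14(1+\lambda^2)Q&0\end{pmatrix}dz .
\end{equation}
The twist has moved the pole at $\lambda=0$ from an entry with zeros to an entry without zeros, so that Lemma \ref{dpw} applies.

A solution of $d\Psi=\Psi\eta$ has rows $(\lambda\phi',\phi)$. We define $\Psi$ by the same rule in any other coordinate $\zeta$. This multiplies $\Psi$ on the right by
\begin{equation}\label{change}
\begin{pmatrix}(z')^{1/2}&0\\ \lambda\,((z')^{-1/2})'&(z')^{-1/2}\end{pmatrix},\qquad z'=dz/d\zeta .
\end{equation}
The factor $F$ in $\Psi=FB$ is then multiplied on the right by a diagonal unitary matrix independent of $\lambda$, which does not affect \eqref{sym}. For $|\lambda|=1$ define $\mu>0$ by
\[
4\mu^2=1+w(\lambda+\lambda^{-1}).
\]
The exponents of \eqref{ode} at each puncture are $\frac12\pm\mu$. The maximum of $\mu$ is $\mu_*=\frac12\sqrt{1+2w}<\frac34$, and its minimum exceeds $\frac16$.

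\begin{lemma}\label{unitary}
The equation $d\Psi=\Psi\eta$ has a solution on the universal cover of $M$, with values in smooth loops, whose monodromy is unitary for all $\lambda\in S^1$.
\end{lemma}

\begin{proof}
The orbifold fundamental group of $M/D_3$ acts, up to sign, on the solutions of \eqref{ode}. It is generated by rotations of orders $3$ and $2$ whose product is a half turn around a puncture. Up to sign, these three elements have traces $1$, $0$ and $2\cos\pi\mu$. Two non-commuting elements of $\SU(2)$ with traces $1$ and $0$ can have a product with any trace in $(-\sqrt3,\sqrt3)$, and an irreducible pair in $\SL(2,\C)$ is determined up to conjugation by these three traces. Since $\frac16<\mu<\frac56$, the representation is irreducible and unitarizable for every $\lambda\in S^1$.

Start with the solution which is the identity at a base point. By irreducibility, the invariant positive Hermitian form of determinant one is unique and depends smoothly on $\lambda$. Multiply the solution on the left by its square root.
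\end{proof}

Fix such a solution $\Psi=FB$. The factor $F$ has the same monodromy as $\Psi$, and this monodromy is trivial at $\lambda=\pm i$, where $S=0$. So \eqref{sym} defines a conformal minimal immersion $f\colon M\to S^3$, which we call the \emph{trinoid of weight $w$}.

\subsection{The ends}

At the puncture $z=1$ we use the coordinate $\zeta=x+iy$ given by $e^{-\zeta}=t=(z-1)/(z+1)$, and we carry it to the other punctures by rotation. We allow ourselves to add a constant to $x$.

\begin{proposition}\label{ends}
For each end of the trinoid there is an isometry $k$ of $S^3$ such that
\[
f=k\circ f_w+O(e^{-x/2}),\qquad u=u_w+O(e^{-x/2}),\qquad Q=w+O(e^{-2x})
\]
in the coordinate $\zeta$, with all derivatives. In this coordinate $B^{\pm1}=O(e^{\mu_*x})$, uniformly for $|\lambda|\leq1$.
\end{proposition}

\begin{proof}
The symmetry $z\mapsto1/z$ is $t\mapsto-t$. So in the coordinate $\zeta$ the function $Q$ is a power series in $e^{-2\zeta}$ with constant term $w$, and \eqref{ode} reads $\phi''=(\frac14+S)\phi$. Hence
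\[
\eta=\big(A+O(e^{-2\zeta})\big)d\zeta,\qquad A=\begin{pmatrix}0&\lambda^{-1}\\ \lambda\mu^2&0\end{pmatrix}.
\]
The eigenvalues $\pm\mu$ of $A$ differ by less than $2$. The method of Frobenius therefore gives
\[
\Psi=Ce^{\zeta A}P,\qquad P={\rm Id}+O(e^{-2\zeta}),
\]
where $C$ is a smooth loop, and $P$ is holomorphic in $e^{-2\zeta}$ and in $\lambda$ near $S^1$. On the circle, $|B^{\pm1}|=|\Psi^{\pm1}|=O(e^{\mu_*x})$. The last assertion follows by the maximum principle.

The monodromy $Ce^{2\pi iA}C^{-1}$ is unitary, with distinct eigenvalues for $\lambda\neq\pm i$. Thus $CAC^{-1}$ is Hermitian on $S^1$. Write $Ce^{\zeta A}=F_0B_0$. A translation in $y$ multiplies this map on the left by a unitary loop, so $B_0$ depends only on $x$. By Lemma \ref{dpw}, the form $\alpha_0=F_0^{-1}dF_0$ is given by \eqref{alpha} with $Q=w$ and $u=u_0(x)$. By \eqref{gauge},
\[
\alpha_0(\partial_y)=iB_0AB_0^{-1},\qquad B_0'B_0^{-1}=-i\alpha_0(\partial_y)-\alpha_0(\partial_x).
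\]
Taking determinants in the first identity shows that $u_0$ satisfies \eqref{first}. By \eqref{GC} it is not constant, because $w\neq\frac12$. So $u_0=u_w$ after a translation of $x$, and $F_0$ defines a surface $k\circ f_w$.

As $F_0$ is unitary and $\partial_\lambda\alpha_0$ is bounded, the $H^1$-norm of $F_0(x,0)$ is $O(x)$. Hence that of $B_0^{\pm1}$ is $O(x^2e^{\mu_*x})$. Since $2-2\mu_*>\frac12$, we get
\[
B_0PB_0^{-1}={\rm Id}+O(e^{-x/2})
\]
in $H^1$. This holds with all derivatives in $x$ and $y$, because $B_0'B_0^{-1}$ is periodic. The factors in $B_0PB_0^{-1}=F_1B_1$ obey the same estimate. Now $\Psi=(F_0F_1)(B_1B_0)$, so $F=F_0F_1$, and \eqref{sym} completes the proof.
\end{proof}

Let $\cF_1,\cF_2,\cF_3$ be the outward fluxes of the ends. By Proposition \ref{ends} and \eqref{flux},
\begin{equation}\label{triangle}
|\cF_j^\pm|=w,\qquad \cF_1+\cF_2+\cF_3=0 .
\end{equation}
In other words, the fluxes form an equilateral triangle in each factor $\R^3$.

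\section{Jacobi fields on the trinoid}\label{se3}

\subsection{Weighted spaces}\label{weighted}

Let $W^k_\pm$ be the space of functions $\psi$ on $M$ for which $e^{\pm x/4}\psi$ is of Sobolev class $W^{k,2}$ for the induced metric. Here $x$ is extended smoothly from the ends to $M$. By means of cutoff functions on the three ends, we regard $\cW^3$ as a space of functions on $M$. We need two standard facts; compare \cite{KMP}.
\begin{enumerate}
\item[(F1)] The operators $\cL\colon W^4_\pm\to W^2_\pm$ are Fredholm. The image of each is the annihilator of the kernel of the other.
\item[(F2)] If $\psi\in W^4_-$ and $\cL\psi\in W^2_+$, then $\psi\in\cW^3\oplus W^4_+$.
\end{enumerate}
They follow from separation of variables in \eqref{jaccyl}. The potential is at most $2$. So on the modes $|m|\geq2$ the Dirichlet problem on a half-cylinder is coercive for both weights. On the modes $|m|\leq1$, Lemma \ref{modes} allows variation of constants, starting from infinity for $W_+$ and from a finite point for $W_-$. Finally, $e^{2u}\cL$ differs from the operator in \eqref{jaccyl} by a potential of size $O(e^{-x/2})$. This perturbation is compact for each weight, and it maps $W_-$ to $W_+$.

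\subsection{Axial Jacobi fields}

\begin{definition}
A complex-valued Jacobi field $\psi$ on the trinoid is called \emph{axial} if on each end $\psi=c\,u_w'+O(e^{-\varepsilon x})$ for some $c\in\C$ and $\varepsilon>0$.
\end{definition}

These fields slide the ends along their axes. By (F1) they form a finite-dimensional space $\mathcal A$. We may take $\varepsilon\leq\frac12$, and then the expansion can be differentiated, by elliptic regularity.

\begin{lemma}\label{killing}
If $K\in\mathfrak{so}(4)\otimes\C$ and $\psi_K$ is axial, then $K=0$.
\end{lemma}

\begin{proof}
By Lemma \ref{modes} and Proposition \ref{ends}, $K$ commutes with all three fluxes. By \eqref{triangle}, each of $K^+$ and $K^-$ is then parallel to two independent vectors.
\end{proof}

\begin{theorem}\label{rigid}
The trinoid has no nonzero axial Jacobi field.
\end{theorem}

The idea of the proof is as follows. A Jacobi field can be corrected by a tangent vector field so that it preserves the conformal structure of $M$. The divergence of the correction is again a Jacobi field, and this defines an endomorphism of $\mathcal A$. An eigenvector gives a bounded parallel endomorphism for one of the connections $d+\alpha^\lambda$. We rule that out with the explicit form \eqref{pot}.

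\begin{proof}[Proof of Theorem \ref{rigid}]
Let $\psi\in\mathcal A$. We claim that there is a unique bounded vector field $\xi\,\partial_z$ on $M$ with
\begin{equation}\label{xi}
\xi_{\bar z}=-\overline Qe^{-2u}\psi ,
\end{equation}
and that on each end, in the coordinate $\zeta$,
\begin{equation}\label{xias}
\xi=c\,we^{-2u_w}+c'+O(e^{-\varepsilon x}),\qquad c'\in\C .
\end{equation}

Indeed, $c\,we^{-2u_w}$ solves \eqref{xi} on the end up to $O(e^{-\varepsilon x})$. After subtracting these terms we are left with a Beltrami differential on $\C P^1$ which is of class $C^\varepsilon$ and vanishes at the punctures. It is the $\overline\partial$-derivative of a vector field of class $C^{1,\varepsilon}$ vanishing at the three punctures. This gives \eqref{xias}, and elliptic regularity gives its derivatives. A bounded holomorphic vector field on $M$ vanishes at three points of $\C P^1$, so it is zero. The claim follows.

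Define a $(1,0)$-form $\sigma\,dz$, a function $\psi_1$ and a quadratic differential $q\,dz^2$ by
\[
\sigma=Q\xi-2\psi_z,\qquad \psi_1=\xi_z+2u_z\xi,\qquad q=\sigma_z-2u_z\sigma+Q\psi_1 .
\]
From \eqref{GC}, \eqref{jac} and \eqref{xi} we get
\begin{equation}\label{rec}
\sigma_{\bar z}=e^{2u}\psi,\qquad 2(\psi_1)_{\bar z}=-e^{2u}\xi+\overline Qe^{-2u}\sigma ,
\end{equation}
and therefore
\[
q_{\bar z}=e^{2u}\big(\psi_z+\tfrac12\sigma-\tfrac12Q\xi\big)=0,\qquad
(\psi_1)_{z\bar z}=-\tfrac12\big(e^{2u}+|Q|^2e^{-2u}\big)\psi_1+\tfrac12\overline Qe^{-2u}q .
\]
On each end, \eqref{xias} gives, up to exponentially small terms,
\[
\sigma=c\,e^{2u_w}+c'w,\qquad \psi_1=c'u_w',\qquad q=0 .
\]
So $q\,dz^2$ has at most three simple poles on $\C P^1$, and it vanishes. Thus $\psi_1\in\mathcal A$, and $\psi\mapsto\psi_1$ is a linear endomorphism of $\mathcal A$. Assume that $\mathcal A\neq0$, and let $\psi$ be an eigenvector.

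Suppose that $\psi_1=0$. Then $q=0$ says that $e^{-2u}\overline\sigma\,\partial_z$ is a holomorphic vector field. It is bounded, so $\sigma=0$. Now \eqref{rec} gives $\psi=0$, a contradiction.

Hence $\psi_1=\lambda^{-1}\psi$ for some $\lambda\in\C^*$. Put
\[
X=\begin{pmatrix}\psi&e^u\xi\\ \lambda e^{-u}\sigma&-\psi\end{pmatrix}.
\]
Then $dX=[X,\alpha^\lambda]$. Indeed, the $dz$-part of this equation consists of the definitions of $\sigma$ and $\psi_1$ and the equation $q=0$, while its $d\bar z$-part consists of \eqref{xi} and \eqref{rec}.

If $\lambda=\pm i$, then $F^\lambda X(F^\lambda)^{-1}$ is constant. By \eqref{sym}, $\psi$ is then a linear combination of the entries of $Nf^{-1}$ or of $f^{-1}N$. So it has the form $\psi_K$, which contradicts Lemma \ref{killing}.

Let $\lambda\neq\pm i$. Replacing $(X,\lambda)$ by $(X^*,1/\bar\lambda)$ if necessary, we may assume that $|\lambda|\leq1$. By \eqref{gauge}, the matrix $Y=B^{-1}XB$ satisfies $dY=[Y,\eta]$. In particular it is holomorphic. With $p=Y_{12}$, this equation reads, in the coordinate $z$,
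\begin{equation}\label{third}
Y_{11}=\tfrac12\lambda p',\qquad Y_{21}=\lambda^2\big(Sp-\tfrac12p''\big),\qquad p'''=4Sp'+2S'p .
\end{equation}
A change of coordinate conjugates $Y$ by \eqref{change}, so $p\,\partial_z$ is a holomorphic vector field on $M$. On the ends $X$ is bounded, and Proposition \ref{ends} bounds this vector field by a multiple of
\[
e^{2\mu_*x}|\partial_\zeta|=|t|^{1-2\mu_*}|\partial_t| .
\]
As $2\mu_*<2$, it extends holomorphically to $\C P^1$. So $p'''=0$, and \eqref{third} shows that $Sp^2$ is constant. The function $S$ vanishes at $z=0$, but not identically. Therefore $p=0$, so $Y=0$ and $X=0$. This contradiction proves the theorem.
\end{proof}

\subsection{The linear problem}

Fix a nonzero smooth function $\chi\geq0$ with compact support in $M$, and put $\cK=\{\chi\psi_K\mid K\in\mathfrak{so}(4)\}$. By analyticity and Lemma \ref{killing}, $\psi_K$ does not vanish on an open set unless $K=0$. Hence
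\begin{equation}\label{pair}
\cK\longrightarrow\Lambda^2\R^4,\qquad \kappa\longmapsto\int_M\kappa\,f\wedge N
\end{equation}
is an isomorphism. It remains one for all immersions which are $C^1$-close to $f$ on the support of $\chi$. Let $\cW_0\subset\cW^3$ be spanned by the three copies of $u_w'$.

\begin{proposition}\label{linear}
The operator
\[
(\cW_0\oplus W^4_+)\oplus\cK\longrightarrow W^2_+,\qquad(\psi,\kappa)\longmapsto\cL\psi-\kappa
\]
is an isomorphism.
\end{proposition}

\begin{proof}
By Theorem \ref{rigid}, $\cL$ is injective on $W^4_+$. So by (F1) and (F2), the operator $\cL\colon\cW^3\oplus W^4_+\to W^2_+$ is surjective, and its kernel is the kernel of $\cL$ on $W^4_-$. This kernel projects isomorphically onto a subspace $\mathcal J\subset\cW^3$. An element $\psi\in\cW^3$ lies in $\mathcal J$ if and only if $\cL\psi\in\cL(W^4_+)$. By (F1) and Green's formula, this means that $\psi$ is orthogonal to $\mathcal J$ for the sum of the three Wronskians. So $\mathcal J$ is Lagrangian, of dimension $9$. The operator in the proposition therefore has index $9-15+6=0$.

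Suppose that $\cL\psi=\kappa$. By Lemma \ref{modes}, the Wronskian of $u_w'$ with any $\psi_K$ vanishes. Green's formula gives $\int\kappa\psi_K=0$ for all $K$, so $\kappa=0$. Then $\psi$ is axial, and it vanishes.
\end{proof}

\section{Closed surfaces}\label{se4}

From now on we fix $g\geq2$ and a weight $w_0\in(0,4/9)$ with $\Theta'(w_0)\neq0$. Constants may depend on these choices.

\subsection{A rigid configuration of fluxes}

Let $G$ be a connected trivalent graph with $2g-2$ vertices, one of which is called $v_0$. Orient its edges and number them $j=1,\dots,3g-3$. If $P=(P_j)$ assigns a vector to each edge, let $b_v(P)$ be the sum of the $P_j$ over the edges leaving $v$, minus their sum over the edges entering $v$.

\begin{lemma}\label{graph}
There are such a graph $G$ and unit vectors $P^0_j\in\R^3$, with $b_v(P^0)=0$ for all $v$, for which the map
\[
P\longmapsto\big((b_v(P))_{v\neq v_0},\ (|P_j|)_j\big)
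\]
is a submersion at $P^0$.
\end{lemma}

\begin{proof}
Choose $x_0,\dots,x_g\in\R^3$ with $|x_k-x_l|=1$ for $0<|k-l|\leq3$. Start with the sphere made of two copies of the triangle $x_0x_1x_2$. For $k=3,\dots,g$, subdivide a face $x_{k-3}x_{k-2}x_{k-1}$ by the new vertex $x_k$. The result is an abstract triangulated sphere with $2g-2$ faces. Let $G$ be its dual graph.

The map $(b_v)_{v\neq v_0}$ is surjective, as $G$ is connected. Since $G$ is planar, its kernel consists of the assignments $P_j=y_k-y_l$, where $y_0,\dots,y_g\in\R^3$ are arbitrary and $x_k$, $x_l$ lie to the left and right of the edge $j$. Let $P^0$ correspond to $y=x$. The vectors from $x_k$ to its at most three earlier neighbours are linearly independent. Moving $y_1,y_2,\dots$ in turn, we can thus prescribe the first variations of all the lengths.
\end{proof}

Let $\mathcal C$ be the set of $\cF\in\Lambda^2\R^4$ for which $|\cF^+|$ and $|\cF^-|$ have a common value $w(\cF)\in(0,1/2)$. These are the fluxes of rotational cylinders. Put
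\[
\cF^0_j=(w_0P^0_j,\,w_0P^0_j)\in\mathcal C .
\]
Apply Lemma \ref{graph} to both factors $\R^3$, with the same variation of the lengths. We obtain a submanifold $\mathcal S\subset\mathcal C^{3g-3}$ through $\cF^0$ on which
\[
b_v=b_v(\cF)\quad(v\neq v_0)\qquad\text{and}\qquad w_j=w(\cF_j)
\]
are coordinates.

For $\cF\in\mathcal S$ near $\cF^0$, choose $k_j(\cF)\in\SO(4)$ smoothly so that it carries $w_j\,\epsilon_3\wedge\epsilon_4$ to $\cF_j$. Consider the cylinders
\[
D_j(\cF,\theta)(s,y)=k_j(\cF)\,R_\theta\,f_{w_j}\big(T(w_j)s,\,y\big),\qquad\theta\in\R .
\]
By \eqref{per}, for every integer $n$,
\begin{equation}\label{shift}
D_j(\cF,\theta)(s+n,y)=D_j\big(\cF,\theta+n\Theta(w_j)\big)(s,y).
\end{equation}
The stabilizer of $\epsilon_3\wedge\epsilon_4$ in $\SO(4)$ is the diagonal torus, and the reflections $x\mapsto-x$ and $y\mapsto-y$ of $f_w$ are induced by isometries of $S^3$. So a rotational end with outward flux $\pm\cF_j$ is the end $s\to\pm\infty$ of some $D_j(\cF,\theta)$.

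\subsection{Deformations of the trinoids}

By \eqref{triangle}, for each vertex $v$ there is a rotated copy $f_v$ of the trinoid of weight $w_0$ whose outward fluxes are $\pm\cF^0_j$. Here $j$ runs through the edges at $v$, and the sign is $+$ for the edges leaving $v$. Far out, the corresponding end is a normal graph over a cylinder $D_j(\cF^0,\theta^0_{v,j})$, and the normals agree asymptotically. By \eqref{shift}, we may arrange that the half-cylinder $\pm s\geq0$ begins as far out as we like.

Using cutoff functions, choose immersions $f_v(\cF,\theta_v)$ of $M$ with the following properties.
\begin{itemize}
\item They depend smoothly on $\cF$ and on $\theta_v=(\theta_{v,j})\in\R^3$ near $(\cF^0,\theta_v^0)$.
\item Their ends are exactly the halves $\pm s\geq0$ of the cylinders $D_j(\cF,\theta_{v,j})$.
\item The trinoid $f_v$ is the normal graph over $f_v(\cF^0,\theta^0_v)$ of a function $\varphi^0_v\in W^4_+$ which is small in $C^2$.
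\end{itemize}
The complement of the three half-cylinders will be called the \emph{core}; we let it contain the support of $\chi$. By Proposition \ref{ends}, the passage from the conformal parametrization to the parametrization as a graph does not change $W^k_+$ or $\cW_0\oplus W^4_+$. The weight is now $e^{\delta|s|}$, with $\delta=T(w_0)/4$.

\begin{lemma}\label{ift}
For $\cF$ near $\cF^0$ and $h_v$ near $0$ in $W^2_+$, there are $(\theta_v,\varphi_v,\kappa_v)\in\R^3\times W^4_+\times\cK$ near $(\theta^0_v,\varphi^0_v,0)$, depending smoothly on $(\cF,h_v)$, such that the normal graph of $\varphi_v$ over $f_v(\cF,\theta_v)$ has mean curvature $h_v+\kappa_v$. Moreover, $\kappa_v=0$ if and only if
\begin{equation}\label{balance}
b_v(\cF)=d_v:=\frac1{2\pi}\int h_v\,f\wedge N ,
\end{equation}
the integral being taken over that graph.
\end{lemma}

\begin{proof}
Over $D_j(\cF,\theta)$, the mean curvature $H_j(\varphi)$ of the graph of $\varphi$ is a smooth function of $w_j$, of $s$ and of the 2-jet of $\varphi$. It has period $1$ in $s$, and $H_j(0)=0$. As $W^{2,2}$ is an algebra in dimension two, the mean curvature is a smooth map of $(\cF,\theta_v,\varphi_v)$ with values in $W^2_+$. At the trinoid, its derivative is $\cL$ applied to the normal component of the variation. Taking normal components identifies the variations of $(\theta_v,\varphi_v)$ with $\cW_0\oplus W^4_+$. So the first assertion follows from Proposition \ref{linear} and the implicit function theorem.

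By \eqref{flux}, $2\pi(b_v-d_v)=\int\kappa_v\,f\wedge N$. The second assertion follows, since \eqref{pair} is an isomorphism.
\end{proof}

\subsection{Joining the ends}

\begin{theorem}\label{glue}
There are an interval $I$ around $\Theta(w_0)$ and constants $n_0$, $C$ with the following property. For all integers $n_j\geq n_0$ and $m_j$ with $2\pi m_j/n_j\in I$, $1\leq j\leq3g-3$, there is a minimal immersion $f_{n,m}$ into $S^3$ of a closed orientable surface of genus $g$, made of $2g-2$ cores and $3g-3$ necks joined according to $G$, such that:
\begin{enumerate}
\item the cores are $C^2$-close to the cores of the trinoids $f_v$;
\item the $j$-th neck is the normal graph, over the part $0\leq s\leq n_j$ of a cylinder $D_j(\cF,\theta)$, of a small function whose 2-jet is bounded by $C(e^{-\delta s}+e^{-\delta(n_j-s)})$;
\item the weights $w_j$ lie in a fixed compact interval around $w_0$ on which $\Theta'\neq0$, and $|n_j\Theta(w_j)-2\pi m_j|\leq C$.
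\end{enumerate}
\end{theorem}

\begin{proof}
Fix $\rho>0$ so small that Lemma \ref{ift} applies, with bounded derivatives, for $\|h_v\|\leq\rho$ and for $\cF$ in the box
\[
\mathcal B=\{|b_v|\leq\rho\ \ (v\neq v_0),\quad|w_j-w_0|\leq\rho\}\subset\mathcal S .
\]
We also require $\Theta'\neq0$ on $[w_0-\rho,w_0+\rho]$. Let $I$ be a compact neighbourhood of $\Theta(w_0)$ in the interior of the image of this interval.

We first choose the functions $h_v$. Consider an edge $j$ from $v$ to $v'$, and write $n=n_j$. On $0\leq s\leq n$ put $\varphi=\varphi_v$ and $\widetilde\varphi(s,y)=\varphi_{v'}(s-n,y)$. Choose functions $\beta$ and $\tau$ of $s$ which drop from $1$ to $0$ on $[2n/3,2n/3+1]$ and on $[n/2-1,n/2+1]$ respectively, with derivatives bounded independently of $n$. Put $\widetilde\beta(s)=\beta(n-s)$ and
\[
E_j=H_j(\beta\varphi+\widetilde\beta\widetilde\varphi)-\beta H_j(\varphi)-\widetilde\beta H_j(\widetilde\varphi).
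\]
This function is supported in $[n/3-1,\,2n/3+1]$. We ask that the functions $h_v$ vanish on the cores, and that on the two ends belonging to each edge
\begin{equation}\label{fix}
h_v(s,y)=-\tau E_j(s,y),\qquad h_{v'}(s-n,y)=-(1-\tau)E_j(s,y),
\end{equation}
where the right-hand sides are extended by zero.

On $[n/3-1,n/3]$, the expression $E_j$ vanishes when $\widetilde\varphi=0$. There $\widetilde\varphi$ is of size $e^{-2\delta n/3}$, while the weight is of size $e^{\delta n/3}$. On $[n/3,n/2+1]$, it vanishes when either $\varphi$ or $\widetilde\varphi$ does, and $\widetilde\varphi$ is $O(e^{-\delta n/2})$. It follows that the map
\[
W^4_+\times W^4_+\longrightarrow W^2_+,\qquad(\varphi_v,\varphi_{v'})\longmapsto\tau E_j
\]
and its derivative are $O(e^{-\delta n/3})$ on the relevant neighbourhood. The same holds for the other half of \eqref{fix}. For large $n_0$, the system \eqref{fix} is therefore a fixed point problem for a contraction. Its solution $(h_v)$ depends continuously on $\cF\in\mathcal B$, and it is $O(e^{-\delta n_0/3})$.

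Now $\theta_{v,j}$ and $d_v$ are continuous functions on $\mathcal B$. The former are bounded independently of the $n_j$, and the latter are $O(e^{-\delta n_0/3})$. For large $n_0$, the map
\[
\big((b_v),(w_j)\big)\longmapsto\Big((d_v)_{v\neq v_0},\ \Big(\Theta^{-1}\Big(\frac{2\pi m_j+\theta_{v',j}-\theta_{v,j}}{n_j}\Big)\Big)_j\Big)
\]
sends $\mathcal B$ into itself. By Brouwer's theorem it has a fixed point $\cF$. There $\kappa_v=0$ for $v\neq v_0$, by \eqref{balance}. Also, by \eqref{shift},
\[
D_j(\cF,\theta_{v',j})(s-n_j,y)=D_j(\cF,\theta_{v,j})(s,y).
\]
So the two ends belonging to an edge are graphs over the same cylinder.

Take the graphs of the $\varphi_v$ over the cores, and join them by the graphs of $\beta\varphi+\widetilde\beta\widetilde\varphi$ over $0\leq s\leq n_j$. This is a closed immersed surface. The normals match, so it is orientable, and its genus is $g$. On a neck its mean curvature is
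\[
E_j-\beta\tau E_j-\widetilde\beta(1-\tau)E_j=0 .
\]
The mean curvature of the whole surface is thus $\kappa_{v_0}$. Since the surface is closed, \eqref{flux} gives $\int\kappa_{v_0}f\wedge N=0$, whence $\kappa_{v_0}=0$ by \eqref{pair}. The surface is minimal and of class $C^2$, hence smooth. Properties (1)--(3) hold by construction and the Sobolev inequality.
\end{proof}

\section{Conformal types and the number of surfaces}\label{se5}

Two immersions are called \emph{congruent} if they differ by an isometry of $S^3$ and a reparametrization. We can now address the questions from the introduction.

\begin{question}\label{q1}
Let $g\geq2$. Are there infinitely many congruence classes of closed immersed minimal surfaces of genus $g$ in $S^3$? Are their conformal types Zariski dense in $\mathcal M_g$?
\end{question}

Let $\gamma_j$ be the middle circle of the $j$-th neck of $f_{n,m}$, and put $L_j=n_jT(w_j)$.

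\begin{lemma}\label{ext}
The extremal length of the homotopy class of $\gamma_j$ is $2\pi/(L_j+O(1))$. The flux across $\gamma_j$ is $\cF_j+O(e^{-\delta n_j/2})$.
\end{lemma}

\begin{proof}
The second statement is immediate from Theorem \ref{glue}(2). By the same estimate, the conformal class of the neck contains a metric which lies between $(1+\varepsilon(x))^{\mp1}(dx^2+dy^2)$, $0\leq x\leq L_j$, where $\varepsilon$ and $\int\varepsilon\,dx$ are uniformly bounded. The Cauchy--Schwarz inequality on the circles $x={\rm const}$ bounds the extremal length from above by $2\pi/(L_j-C)$.

For the lower bound, use $1+\varepsilon$ times this metric on the $j$-th neck. Add a large fixed multiple of the induced metric on the cores and on collars of fixed width around them, and use zero elsewhere. The area is $2\pi L_j+O(1)$. A curve homotopic to $\gamma_j$ either stays in the neck, or it meets a core and leaves a disc of fixed radius there. In both cases its length is at least $2\pi$.
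\end{proof}

The following theorem answers both parts of Question \ref{q1} affirmatively.

\begin{theorem}\label{main}
Let $g\geq2$, and let $Z\subset\mathcal M_g$ be a proper closed algebraic subvariety. There is a constant $c>0$ such that, for all sufficiently large $a$, there are at least $c\,a^{6g-6}$ pairwise non-congruent minimal immersions into $S^3$ of the closed orientable surface of genus $g$ which have area at most $a$ and conformal type outside $Z$.
\end{theorem}

\begin{proof}
Let $X_0$ be the stable curve with dual graph $G$. Opening its nodes by $z\widetilde z=t_j$ gives its Kuranishi family $X_t$, where $t$ lies in a polydisc in $\C^{3g-3}$. When all $n_j$ are large, Lemma \ref{ext} shows that the conformal type of $f_{n,m}$ is close to $X_0$. It is therefore some $X_t$, with vanishing cycles $\gamma_j$. The proof of Lemma \ref{ext} applies also to the plumbing cylinders of $X_t$. Comparing the results, we get
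\begin{equation}\label{plumb}
-\log|t_j|=L_j+O(1).
\end{equation}

The closure of $Z$ in $\overline{\mathcal M}_g$ is a proper subvariety. So there is a nonzero convergent power series $\Pi(t)$ which vanishes whenever $t$ is small and $X_t\in Z$. The set of exponents occurring in $\Pi$ has finitely many minimal elements $J_0,\dots,J_l$ for the product order. Hence $\Pi=\sum_kt^{J_k}\Pi_k(t)$, with $\Pi_k$ holomorphic and $\Pi_k(0)\neq0$. Choose $\ell\in\R_{>0}^{3g-3}$ for which the numbers $J_k\cdot\ell$ are distinct. If the vector $(-\log|t_j|)$ is large and its direction is close enough to that of $\ell$, then one term of the sum dominates, and $\Pi(t)\neq0$.

Shrink $I$ so that the numbers $T(w_j)$ are close to $T(w_0)$ for large $n$; this is possible by Theorem \ref{glue}(3). By \eqref{plumb}, there is then a narrow open cone $\mathcal O$ around $\ell$ such that the conformal type of $f_{n,m}$ lies outside $Z$ for all large $n\in\mathcal O$. For large $R$, the number of pairs $(n,m)$ with
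\[
n\in\mathcal O,\qquad R/2\leq|n|\leq R,\qquad 2\pi m_j/n_j\in I
\]
is at least a constant times $R^{6g-6}$. The corresponding surfaces have area $O(R)$.

It remains to show that a congruence class contains only a bounded number of them. An essential simple closed curve which is not homotopic to any $\gamma_j$ crosses one of the long necks, so it has large extremal length. The curves $\gamma_j$ are therefore determined by the induced metric, up to order and homotopy. Suppose that $f_{n,m}$ and $f_{n',m'}$ are congruent. We compare the extremal lengths of these curves and the norms of their fluxes. After a permutation of the indices, Lemma \ref{ext} gives
\[
L_j'=L_j+O(1),\qquad w_j'=w_j+O(1/R).
\]
Since $n_j=L_j/T(w_j)$, we get $n_j'=n_j+O(1)$. Theorem \ref{glue}(3) then gives $m_j'=m_j+O(1)$. This finishes the proof.
\end{proof}

\begin{remark}\mbox{}
\begin{enumerate}
\item[(i)] The curves which are nontrivial unramified coverings lie in a proper subvariety of $\mathcal M_g$. For $g\geq3$, so do the curves with a nontrivial automorphism. We may thus require the surfaces in Theorem \ref{main} not to be coverings of other minimal surfaces and, for $g\geq3$, to have no nontrivial holomorphic automorphism.
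\item[(ii)] By the area bound of \cite{CW}, the surfaces $f_{n,m}$ with large $n$ are not embedded. The theorem says nothing about the finiteness of the set of embedded surfaces of a given genus.
\item[(iii)] The conformal types of the $f_{n,m}$ lie near the boundary of $\mathcal M_g$. We do not prove that the conformal types of minimal surfaces are dense in the classical topology, nor that the exponent $6g-6$ is optimal.
\end{enumerate}
\end{remark}

\end{document}
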